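\documentclass{article}
\usepackage{latexsym,amsmath,amssymb}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Definition}{Definition}
\newtheorem{Remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\f}{\mathsf{f}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\rO}{\rho_{\mathsf{O}}}
\newcommand{\uO}{u_{\mathsf{O}}}

\begin{document}

\title{On Uniformly Rotating Solutions of the Euler-Poisson Equations up to the Break-up Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a compact connected family of uniformly rotating gaseous stars which joins the spherical equilibrium to a star at the break-up limit. Along the family, the ratio of centrifugal force to gravity at the equator takes every value in $[0,1]$, and no larger value is possible. The result covers polytropes with $6/5<\gamma\leq 3$ and white dwarfs of any central density. The critical star has a sharp equatorial edge, with an angle between $90^\circ$ and $120^\circ$. For $\gamma\leq 2$ no bar-shaped neutral mode occurs along the family, and for $\gamma\leq 6/5$ there are no uniformly rotating stars with monotone density. The proof rests on the convexity of the gravitational potential as a function of the squared distance from the axis.
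\end{abstract}

\section{Introduction}

A self-gravitating barotropic gas obeys the Euler-Poisson equations
\begin{subequations}\label{EP}
\begin{align}
&\partial_t\rho+\nabla\cdot(\rho v)=0,\\
&\rho(\partial_t v+(v\cdot\nabla)v)+\nabla P=-\rho\nabla\Phi,\\
&\Phi(t,x)=-\mathsf{G}\int\frac{\rho(t,x')}{|x-x'|}dx'
\end{align}
\end{subequations}
for $x\in\RR^3$. We fix a central density $\rO>0$ and make two assumptions on the pressure.\\

{\bf (A):} {\it $P$ is a $C^2$ function of $\rho>0$, $P'>0$, and $\int_0^{1}P'(\rho)\rho^{-1}d\rho<\infty$.}\\

{\bf (B):} {\it $\rho P''(\rho)\leq 2P'(\rho)$ for $0<\rho\leq\rO$.}\\

For the $\gamma$-law $P=\mathsf{A}\rho^\gamma$ they amount to $1<\gamma\leq3$, and in that case we write $\nu=1/(\gamma-1)$. Our subject is the stationary solutions of the form
\begin{equation}\label{ansatz}
\rho=\rho(\varpi,|x_3|),\qquad v=\Omega\,(-x_2,x_1,0),\qquad \varpi=\sqrt{x_1^2+x_2^2},
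\end{equation}
where $\Omega$ is a constant and $\rho$ has compact support. The natural measure of the rotation is
\[
q=\frac{\mbox{centrifugal force at the equator}}{\mbox{gravity at the equator}}.
\]
Equilibrium requires $q\leq1$. The case $q=1$ is the break-up, or mass-shedding, limit.

\medskip

Since the work of J. H. Jeans \cite{Jeans} it has been expected that a sufficiently compressible star can be spun up through axisymmetric equilibria until $q=1$, when its equator becomes a sharp edge. The computations of R. A. James \cite{James} and I. Hachisu \cite{Hachisu} support this picture. James also found that, for $\nu>0.808$, break-up comes before any bifurcation to ellipsoidal figures.

The rigorous theory of single stars in uniform rotation has been concerned with slow rotation. It goes back to L. Lichtenstein \cite{Lich} and U. Heilig \cite{Heilig}. J. Jang and T. Makino \cite{JM} applied the implicit function theorem to an integral equation for the enthalpy. For $6/5<\gamma<2$ and for white dwarfs, they obtained solutions of given central density near the spherical one, and they proved oblateness for slowly rotating polytropes. W. A. Strauss and Y. Wu \cite{SW17} constructed slowly rotating stars of given mass. The families constructed in the recent stability studies \cite{CLW,Wang} are also local. For $\gamma>4/3$, Y. Y. Li \cite{Li} adapted the variational method of \cite{AB} to constant $\Omega$. He proved existence for small $\Omega$ and non-existence for large $\Omega$.

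The closest global results are those of Strauss and Wu \cite{SW19,SW20}. For $6/5<\gamma<2$, $\gamma\neq4/3$, and for white dwarfs, they found connected sets of rotating stars along which the supports or the densities are unbounded. Their angular velocity has to decay at infinity, so uniform rotation is excluded. Wu \cite[Section 5]{Wu} asks whether global continuation is possible for constant angular velocity, and whether it is possible for $\gamma>2$. The singularities that the surface of a uniformly rotating star might have were classified by S. Chanillo and G. S. Weiss \cite{CW}. We know of no earlier existence proof for a gaseous star at break-up.

The aim of this article is to continue the uniformly rotating solutions of \cite{JM} to $q=1$. Under {\bf (A)} and {\bf (B)} we assume only that the non-rotating star has finite radius. We then obtain a compact connected set of stars on which $q$ takes all values in $[0,1]$. There is no smallness condition, no condition on the linearized operator, and no blow-up alternative. This answers the first of Wu's two questions for $6/5<\gamma\leq3$, and the second for uniform rotation with $2<\gamma\leq3$.

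The main observation concerns the variable $s=\varpi^2$. If the enthalpy is convex in $s$, then {\bf (B)} makes the density a positive superposition of Maclaurin discs. The potential of each disc is convex in $s$, and the centrifugal potential is linear in $s$. Thus the integral equation preserves convexity in $s$. This rules out dimples and rings, and it also leads to a bound on the radius. Superposing flattened spheroids by means of an Abel equation is a classical device of galactic dynamics \cite{BT}. Its use to produce an invariant convex set appears to be new.

Section 2 sets up the problem and collects the lemmas. Section 3 contains the existence theorem and its proof, apart from the bound on the radius, which is proved in Section 4. Section 5 describes the surface. Section 6 excludes bar-shaped neutral modes, and Section 7 shows that $\gamma>6/5$ is necessary. Section 8 states what remains open.

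\section{Notations and problem setting}

We write $a\vee b=\max(a,b)$, $r=|x|$, $z=x_3$, $s=\varpi^2$ and $B(R)=\{r\leq R\}$. The origin is $O$ and the azimuth is $\phi$. A function is called \emph{symmetric} if it depends only on $s$ and $|z|$, and it is then written as $g(s,z)$. A symmetric function is \emph{oblate} if on every sphere centered at $O$ it is a nonincreasing function of $|z|$. Put
\[
X=x_3\partial_1-x_1\partial_3,\qquad\mbox{so that}\qquad Xg=x_1(2zg_s-g_z)
\]
for symmetric $g$. Oblateness means that $Xg\geq0$ in the quadrant $\{x_1>0,\ x_3>0\}$, in the sense of distributions. Finally let
\[
\K g(x)=\frac1{4\pi}\int\frac{g(x')}{|x-x'|}dx'.
\]
If $g$ is bounded and supported in $B(L)$, then $\K g\in C^1$ and $\|\K g\|_{C^1}\leq C(L)\|g\|_{L^\infty}$. If $g$ is also H\"older continuous, then $\K g\in C^2$.

We use the enthalpy formulation of \cite{JM}. Let $\uO=\int_0^{\rO}dP/\rho$. Define $\f:\,]-\infty,1]\to[0,1]$ by $\f(u)=0$ for $u\leq0$ and by
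\[
\f(u)=\frac{\rho}{\rO}\qquad\mbox{when}\qquad \uO u=\int_0^\rho\frac{dP}{\rho},\quad 0<\rho\leq\rO.
\]
For the $\gamma$-law, $\f(u)=(u\vee0)^\nu$. The derivative of $\f^2$ is a positive multiple of $\rho^2/P'$. Hence {\bf (B)} says that
\begin{equation}\label{fconv}
\f^2\ \mbox{is convex.}
\end{equation}
In particular $\f$ is H\"older continuous with exponent $1/2$, and $\f(u)\leq\sqrt u$ on $[0,1]$.

We measure length in the unit $\mathsf a$ and introduce the parameter $\beta$, where
\[
\mathsf a^2=\frac{\uO}{4\pi\mathsf G\rO},\qquad \beta=\frac{\Omega^2}{2\pi\mathsf G\rO}.
\]
Let $\rho=\rO\f(w)$, where $w\geq0$ and $w(O)=1$. Put
\begin{equation}\label{defu}
\varrho=\f(w),\qquad U=\K\varrho,\qquad u=1+\frac\beta4s+U-U(O).
\end{equation}
Then \eqref{ansatz} solves \eqref{EP} if $w=u$ on the set $\{w>0\}$.

\begin{Definition}
A pair $(w,\beta)$ with $\beta\geq0$ is a monotone star if $w$ is continuous, symmetric, compactly supported and nonincreasing in $s$ and in $|z|$, if $w(O)=1$, and if $w=u$ on $\mathfrak R=\{w>0\}$.
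\end{Definition}

The equatorial radius is $R=\sup_{\mathfrak R}\varpi$. With $S=R^2$, the ratio of the Introduction is
\begin{equation}\label{defq}
q=\frac{\beta}{-4U_s(S,0)}.
\end{equation}
The denominator is positive by Lemma \ref{L1} below. Since $u$ passes from positive values to zero at the equator, we have $(1-q)U_s(S,0)=u_s(S,0)\leq0$. Hence $0\leq q\leq1$.

The non-rotating star is given by the solution $\theta$ of
\begin{equation}\label{LE}
-\frac1{r^2}(r^2\theta')'=\f(\theta),\qquad\theta(0)=1,\quad\theta'(0)=0.
\end{equation}
This solution is unique, because $\f$ is $C^1$ on $]0,1]$. As in \cite[Theorem 2]{JM}, we shall assume\\

{\bf (F):} {\it $\theta$ has a finite zero.}\\

Beyond its zero, $\theta$ is harmonic and negative.

\begin{Definition}
$\mathfrak W$ is the set of continuous, compactly supported, oblate functions $w\geq0$ such that $w(O)=1$ and $s\mapsto w(s,z)$ is convex on $[0,\infty[$ for every $z$.
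\end{Definition}

This set is convex. Each $w\in\mathfrak W$ is nonincreasing in $s$. It is also nonincreasing in $|z|$, because for $0\leq z<z'$
\[
w(s,z')\leq w(s+z'^2-z^2,z)\leq w(s,z).
\]
In particular $w\leq1$.

\begin{Lemma}\label{L1}
Let $\varrho\not\equiv0$ be continuous, symmetric, compactly supported and nonincreasing in $s$ and $|z|$, and let $U=\K\varrho$. Then $U_s<0$ for $s>0$, and $U_z<0$ for $z>0$. If $\varrho$ is oblate, so is $U$. If $\varrho$ is oblate and not spherically symmetric, then $XU>0$ in $\{x_1>0,\ x_3>0\}$.
\end{Lemma}

Proof. The operators $\partial_1,\partial_3,X$ commute with $\triangle$. So $-\partial_1U$ is superharmonic in $\{x_1>0\}$ and $-\partial_3U$ is superharmonic in $\{x_3>0\}$. If $\varrho$ is oblate, $XU$ is superharmonic in the quadrant. Each of these functions is continuous and vanishes on the boundary of its domain and at infinity. By the strong maximum principle, each is positive or identically zero. The first two are not identically zero, since $U>0$ and $U\to0$ at infinity. If $XU\equiv0$, then $U$ and $\varrho$ are spherically symmetric. $\square$\\

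The next lemma, which is proved in the Appendix, is the place where \eqref{fconv} is used.

\begin{Lemma}\label{L2}
Let $w\in\mathfrak W$ vanish outside $B(R)$, and let $\varrho=\f(w)$. There is a Borel function $a=a(\xi,h)\geq0$ of $\xi>0$, $h\in\RR$, such that
\begin{equation}\label{discs}
\varrho(s,h)=\int_0^\infty\sqrt{(a(\xi,h)^2-s)\vee0}\;d\xi,
\end{equation}
and $a^2+h^2\leq R^2$ wherever $a>0$.
\end{Lemma}

Let $W_a$ be the potential, with the kernel $1/(4\pi|x|)$, of the disc in the plane $z=0$ with surface density $\sqrt{(a^2-s)\vee0}$. Writing $d\mu=d\xi\,dh$ on $\{a>0\}$, we have
\begin{equation}\label{Usup}
U(s,z)=\int W_a(s,z-h)\,d\mu.
\end{equation}
We recall the classical formula for a homogeneous spheroid of density $\rho_0$ and semi-axes $a,a,c$ (see \cite[Chapter 3]{EFE}). At every point of $\RR^3$ its potential is
\[
\frac{\rho_0a^2c}4\int_0^\infty\Big[\Big(1-\frac s{a^2+t}-\frac{z^2}{c^2+t}\Big)\vee0\Big]\frac{dt}{(a^2+t)\sqrt{c^2+t}}.
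\]
Letting $c\to0$ with $\rho_0c=a/2$ gives
\begin{equation}\label{W}
W_a(s,z)=\frac{a^3}8\int_0^\infty\Big[\Big(1-\frac s{a^2+t}-\frac{z^2}{t}\Big)\vee0\Big]\frac{dt}{(a^2+t)\sqrt t}.
\end{equation}

\begin{Lemma}\label{L3}
Let $a>0$, $h\in\RR$ and $\ell=\sqrt{a^2+h^2}$.

{\rm(i)} $W_a(s,h)$ is convex in $s$, and strictly convex if $h\neq0$.

{\rm(ii)} $W_a$ is Lipschitz continuous on $\RR^3$ with constant $a$, and $W_a(0,h)\leq a^3/(2\ell)$.

{\rm(iii)} If $0<\delta\leq1$ and $S\geq a^2+\delta\ell^2$, then
\[
W_a(0,h)-W_a(S,h)+S\,\partial_sW_a(S,h)\geq\frac{\delta^2a^3}{100\,\ell},
\]
where $\partial_s$ is the right derivative.
\end{Lemma}

Proof. (i) For $t>h^2$, the bracket in \eqref{W} is a convex, piecewise linear function of $s$ with a corner at
\[
s(t)=\Big(1-\frac{h^2}t\Big)(a^2+t)\leq a^2+t-h^2.
\]
For $t\leq h^2$ it vanishes. If $h\neq0$, then $s(t)$ increases continuously from $0$ to $\infty$, so the convexity is strict.

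(ii) The bracket vanishes unless $\varpi^2<a^2+t$ and $z^2<t$. Hence
\[
|\partial_\varpi W_a|\leq\frac{a^3}4\int_0^\infty\frac{dt}{(a^2+t)^{3/2}\sqrt t}=\frac a2,\qquad
|\partial_zW_a|\leq\frac{a|z|}4\int_{z^2}^\infty\frac{dt}{t^{3/2}}=\frac a2.
\]
For $\varpi\leq a$ we have $\sqrt{\varpi^2+h^2}\geq\ell\varpi/a$. Therefore
\[
W_a(0,h)\leq\frac a\ell\,W_a(0,0)=\frac{\pi a^3}{8\ell}.
\]

(iii) Let $g(s)$ be the bracket, for a fixed $t>h^2$. The quantity $g(0)-g(S)+Sg'(S)$ is nonnegative, and it equals $1-h^2/t$ if $s(t)<S$. This is the case for $h^2<t<h^2+\delta\ell^2$, and for these $t$ we have $a^2+t\leq2\ell^2$. So the left-hand side is at least
\[
\frac{a^3}{8}\int_{h^2}^{h^2+\delta\ell^2}\frac{t-h^2}{(2\ell^2)^{5/2}}\,dt=\frac{\delta^2a^3}{64\sqrt2\,\ell}.\qquad\square
\]

Since $\mu$ gives no mass to the set $\{h=z\}$, formula \eqref{Usup} and Lemma \ref{L3}(i) imply the following.

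\begin{Proposition}\label{P1}
If $w\in\mathfrak W$, then $U=\K\f(w)$ is strictly convex in $s$ for every $z$.
\end{Proposition}

We also need a symmetry result which assumes no decay at infinity. Its proof uses the quotient of two solutions of the linearized equation, a device taken from the work on De Giorgi's conjecture \cite{BCN,AC}.

\begin{Lemma}\label{L4}
Let $u\in C^2(\RR^3)$ be bounded, symmetric and nonincreasing in $|z|$. Suppose that $u\leq u(O)=1$ and $-\triangle u=\f(u)$. Then $u=\theta(r)$.
\end{Lemma}

Proof. Put $\psi_0=-\partial_3u$ and $\psi=Xu$. Both are $C^1$ and vanish on $z=0$. In $z>0$ the function $\psi_0$ is nonnegative and superharmonic. If it were identically zero, $u$ would be a bounded superharmonic function on $\RR^2$, hence a constant, whereas $\triangle u(O)=-1$. So $\psi_0>0$ in $z>0$. By Hopf's lemma, $\sigma=\psi/\psi_0$ is bounded on bounded subsets of $z>0$.

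The continuous vector field $Y=\psi_0\nabla\psi-\psi\nabla\psi_0$ vanishes on $z=0$. We claim that it is divergence free. Differentiating the equation in the sense of distributions, we find for every test function $\chi$
\[
\int Y\cdot\nabla\chi=-\int\f(u)\,[X(\chi\psi_0)+\partial_3(\chi\psi)].
\]
If $\f$ is replaced by a smooth function $F$, the right-hand side becomes $\int F'(u)\chi\,(\psi\psi_0-\psi_0\psi)=0$. The claim follows by uniform approximation of $\f$.

Let $\eta\in C^1$ be radial and compactly supported. Integrate
\[
Y\cdot\nabla(\eta^2\sigma)=\psi_0^2|\nabla(\eta\sigma)|^2-\psi^2|\nabla\eta|^2
\]
over $z>\epsilon$. The boundary term tends to zero as $\epsilon\to0$. Now $\psi$ is $\cos\phi$ times an axisymmetric function, while $\psi_0$ and $\eta$ are axisymmetric. Keeping only the azimuthal part of the gradient, we get
\begin{equation}\label{hardy}
\int_{z>0}\psi^2|\nabla\eta|^2=\int_{z>0}\psi_0^2|\nabla(\eta\sigma)|^2\geq\int_{z>0}\frac{\eta^2\psi^2}{\varpi^2}\geq\int_{z>0}\frac{\eta^2\psi^2}{r^2}.
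\end{equation}

Testing $-\triangle u\geq0$ with $\chi^2(1-u)$ gives $\int\chi^2|\nabla u|^2\leq4\int(1-u)^2|\nabla\chi|^2$. Hence $\int_{B(N)}|\nabla u|^2\leq CN$. Let $\eta_0=(1+r^2)^{-3/8}$. Since $|\psi|\leq r|\nabla u|$, a dyadic summation shows that
\[
J=\int_{z>0}\frac{\eta_0^2\psi^2}{r^2}<\infty.
\]
Apply \eqref{hardy} to $\eta=\eta_0\chi(r/N)$, where $\chi$ is a cutoff equal to $1$ near $0$, and let $N\to\infty$. As $|\nabla\eta_0|\leq3\eta_0/(4r)$, dominated convergence gives $J\leq\frac9{16}J$. Thus $Xu=0$. So $u$ is spherically symmetric and solves \eqref{LE}. $\square$

\section{Results}

We give the set of pairs $(w,\beta)$ the topology of $L^\infty(\RR^3)\times\RR$.

\begin{Theorem}\label{T1}
Assume {\bf (A)}, {\bf (B)} and {\bf (F)}. There is a compact connected set $\mathfrak C$ of monotone stars with the following properties.

{\rm(i)} Every $(w,\beta)\in\mathfrak C$ has $w\in\mathfrak W$ and $u\in C^2(\RR^3)$. The functions $R$ and $q$ are continuous on $\mathfrak C$.

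{\rm(ii)} The spherical star $(\theta\vee0,0)$ belongs to $\mathfrak C$, and it is the only element with $q=0$.

{\rm(iii)} The ratio $q$ takes every value in $[0,1]$ on $\mathfrak C$. In particular, $\mathfrak C$ contains a star at the break-up limit.
\end{Theorem}

We obtain $\mathfrak C$ as a set of fixed points, with $q$ as the parameter. The following principle is due to F. E. Browder \cite{Browder}. We recall its short proof.

\begin{Lemma}\label{L5}
Let $\mathfrak X$ be a nonempty compact convex subset of a Banach space, and let $\mathcal T:[0,1]\times\mathfrak X\to\mathfrak X$ be continuous. Then $F=\{(q,w)\,|\,\mathcal T(q,w)=w\}$ has a compact connected subset which meets both $\{q=0\}$ and $\{q=1\}$.
\end{Lemma}

Proof. Otherwise, by the separation lemma for compact metric spaces \cite[Chapter I]{Whyburn}, $F$ is a disjoint union of compact sets $F_0\supset F\cap\{q=0\}$ and $F_1\supset F\cap\{q=1\}$. Take a continuous function $\chi:[0,1]\times\mathfrak X\to[0,1]$ which equals $1$ on $F_0$ and $0$ on $F_1$. By Schauder's theorem the map $(\chi,\mathcal T)$ has a fixed point, and this point lies in $F$. If it is in $F_0$, then $q=1$. If it is in $F_1$, then $q=0$. Both are impossible. $\square$\\

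Fix $L>0$, and let $\mathfrak W_L$ consist of those $w\in\mathfrak W$ which vanish outside $B(L)$. This is a nonempty closed convex subset of $C(B(L))$. Given $(q,w)\in[0,1]\times\mathfrak W_L$, let $U=\K\f(w)$ and
\begin{align}
E(s)&=U(O)-U(s,0)+sU_s(s,0),\label{defE}\\
A(s)&=U(O)-U(s,0)+q\,sU_s(s,0).\nonumber
\end{align}
Both functions are continuous and vanish at $s=0$, because $sU_s=\frac12\varpi\,\partial_\varpi U$. By Proposition \ref{P1}, $E$ is strictly increasing. Since
\[
A=(1-q)\,(U(O)-U(\cdot,0))+qE,
\]
Lemma \ref{L1} shows that $A$ is strictly increasing too, and that $A\geq E$.

Let $S=R^2$ be the largest number in $]0,L^2]$ such that $A(S)\leq1$. Define
\begin{equation}\label{aux}
\begin{split}
&\beta=-4qU_s(S,0),\qquad\kappa=\frac{1-A(S)}S,\\
&u=1+\frac\beta4s+U-U(O)-\kappa r^2.
\end{split}
\end{equation}
Then $\beta\geq0$ and $0\leq\kappa\leq R^{-2}$, and $\kappa=0$ if $R<L$. The term $-\kappa r^2$ is an artificial confining potential, which will turn out to be absent at the fixed points. By construction,
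\begin{equation}\label{equator}
u(S,0)=0,\qquad u_s(S,0)=(1-q)U_s(S,0)-\kappa\leq0.
\end{equation}
We set
\[
\mathcal T(q,w)=u\vee0\ \mbox{ on }B(R),\qquad\mathcal T(q,w)=0\ \mbox{ outside }B(R).
\]

\begin{Proposition}\label{P2}
$\mathcal T$ is a continuous map of $[0,1]\times\mathfrak W_L$ into $\mathfrak W_L$. The functions $\mathcal T(q,w)$ have a common Lipschitz constant, and $R$ and $\beta$ depend continuously on $(q,w)$.
\end{Proposition}

Proof. By Lemma \ref{L1} and Proposition \ref{P1}, $u$ is oblate and convex in $s$. So \eqref{equator} gives $u\leq0$ on the sphere $r=R$. Therefore $\mathcal T(q,w)$ is continuous and oblate, and it equals $1$ at $O$. For fixed $|z|\leq R$, the function $u\vee0$ is convex and nonnegative on $0\leq s\leq S-z^2$, and it vanishes at the right endpoint. Its extension by zero is convex. Thus $\mathcal T(q,w)\in\mathfrak W_L$.

Since $\f\leq1$, we have $|\nabla U|\leq C(L)$. On $B(R)$,
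\[
\frac{\beta\varpi}2\leq\frac{\beta R}2\leq\sup|\nabla U|,\qquad2\kappa r\leq\frac2L.
\]
This gives the common Lipschitz constant.

Let $(q_j,w_j)\to(q,w)$. Then $U_j\to U$ in $C^1$, and so $A_j\to A$ uniformly on $[0,L^2]$. As $A$ is strictly increasing, $S_j\to S>0$. Hence $\beta_j\to\beta$ and $\kappa_j\to\kappa$. It follows that $\mathcal T(q_j,w_j)\to\mathcal T(q,w)$ pointwise off the sphere $r=R$. The Lipschitz bound makes the convergence uniform. $\square$\\

The next proposition is proved in Section 4.

\begin{Proposition}\label{P3}
There is a number $R_*$, depending only on $\f$, such that $R\leq R_*$ whenever $L>0$, $q\in[0,1]$ and $w=\mathcal T(q,w)$.
\end{Proposition}

Proof of Theorem \ref{T1}. Take $L>R_*$. Let $\mathfrak X$ be the set of those $w\in\mathfrak W_L$ which obey the Lipschitz bound of Proposition \ref{P2}. It is convex and compact, and it contains the range of $\mathcal T$. Lemma \ref{L5} gives a compact connected set $F'$ of fixed points on which $q$ takes every value in $[0,1]$.

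At each fixed point $R<L$, so $\kappa=0$. Thus $u$ is the function in \eqref{defu}, and $(w,\beta)$ is a monotone star. By \eqref{equator} and strict convexity, $u(s,0)>0$ for $s<S$. So $R$ is the equatorial radius, and $q$ is the ratio \eqref{defq}. As $w$ is Lipschitz continuous, $\varrho$ is H\"older continuous and $u\in C^2$.

The map $(q,w)\mapsto(w,\beta)$ is continuous on $F'$, and it is injective by \eqref{defq}. It is therefore a homeomorphism onto its image, which we call $\mathfrak C$. This proves (i) and (iii).

Suppose that $q=0$. Then $\beta=0$, and $u=1+U-U(O)$ is bounded and decreases along rays from $O$. Hence $u\leq0$ outside $B(R)$, and $-\triangle u=\f(u)$ in all of $\RR^3$. Lemma \ref{L4} gives $u=\theta$, which proves (ii). $\square$

\begin{Remark}
By compactness and {\rm(ii)}, as $q\to0$ in $\mathfrak C$ we have $\beta\to0$, and $u\to\theta$ in $C^1$ on bounded sets. So, when the assumptions of \cite{JM} hold, the local uniqueness in \cite[Corollary 1]{JM} identifies the stars of $\mathfrak C$ with small $q$ with the slowly rotating stars constructed there.
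\end{Remark}

{\bf Applications:}\\

\textbullet\ Let $P=\mathsf A\rho^\gamma$ with $6/5<\gamma\leq3$, that is, $1/2\leq\nu<5$. The Lane-Emden function of index $\nu<5$ has a finite zero \cite[Chapter IV]{Chandra}. So Theorem \ref{T1} applies for every central density, including the case $\gamma=4/3$.\\

\textbullet\ For the same laws, $\f$ and $\mathfrak C$ do not depend on $\rO$. The total mass is
\[
M=\Big(\frac{\mathsf A\gamma}{4\pi\mathsf G(\gamma-1)}\Big)^{3/2}\rO^{(3\gamma-4)/2}M_1,\qquad M_1=\int\varrho\,dx,
\]
and $M_1$ is positive and continuous on $\mathfrak C$. If $\gamma\neq4/3$ and $M>0$ is given, this formula determines $\rO$ as a continuous function on $\mathfrak C$. We obtain a compact connected family of stars \emph{of the same mass $M$} which runs from the spherical star to break-up.\\

\textbullet\ For white dwarfs, $P'(\rho)=c_1\rho^{2/3}(1+c_2\rho^{2/3})^{-1/2}$ with $c_1,c_2>0$. Hence $\rho P''\leq\frac23P'$. Condition {\bf (F)} holds for every central density; see \cite{Makino} and \cite[Section 3]{JM}. So white dwarfs of any central density can be continued to break-up.

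\section{Boundedness of the radius}

Here we prove Proposition \ref{P3}. The main task is to exclude degeneration to a thin disc. Once this is done, a sequence of fixed points with $R\to\infty$ converges to a non-rotating star of infinite radius.

Let $w=\mathcal T(q,w)$, with the notation \eqref{aux}. Then $w$ is Lipschitz continuous and vanishes outside $B(R)$, and $U\in C^2$. We use Lemma \ref{L2} with this $R$. Let $0<\delta\leq1/4$.\\

\emph{Step 1: the discs that stay away from the equator.} We have $E(S)\leq A(S)\leq1$. Insert \eqref{Usup} in \eqref{defE}. Right derivatives of convex functions can be taken under the integral sign, by monotone convergence, and each disc makes a nonnegative contribution. If $a^2\leq(1-\delta)S$, then $S-a^2\geq\delta S\geq\delta\ell^2$. So Lemma \ref{L3}(iii) gives
\begin{equation}\label{inner}
\int_{a^2\leq(1-\delta)S}\frac{a^3}\ell\,d\mu\leq\frac{100}{\delta^2}.
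\end{equation}

\emph{Step 2: the remaining discs.} Let $s>0$ and $z>0$. We have
\[
4sU_{ss}+4U_s+U_{zz}=-\varrho.
\]
Convexity gives $U_{ss}\geq0$, and oblateness gives $2zU_s\geq U_z$. Hence $(z^2U_z)_z\leq-z^2\varrho$. Since $\varrho$ is nonincreasing in $z$, integration yields
\[
z\varrho\leq-3U_z\leq-3u_z.
\]
Let $0<s<S$ and $\eta=w(s,0)>0$. On $0<z<\eta^{1/4}$ we use $\varrho\leq\sqrt\eta$. On the rest of the interval where $\varrho>0$ we use $\varrho\leq-3\eta^{-1/4}u_z$. The result is
\begin{equation}\label{column}
\int_{-\infty}^\infty\varrho(s,z)\,dz\leq8\eta^{3/4}.
\end{equation}
Choose $s=(1-2\delta)S$. By convexity, $\eta\leq2\delta$. If $a^2>(1-\delta)S$, then $a^2-s\geq\delta S\geq\delta a^2$. So \eqref{discs} and \eqref{column} give
\begin{equation}\label{outer}
\int_{a^2>(1-\delta)S}a\,d\mu\leq8\delta^{-1/2}(2\delta)^{3/4}\leq14\,\delta^{1/4}.
\end{equation}

\emph{Step 3: a lower bound for $u$.} Write $U=U^{(1)}+U^{(2)}$, where $U^{(1)}$ is the part of \eqref{Usup} with $a^2\leq\frac34S$. Then $U^{(1)}\geq0$. By Lemma \ref{L3}(ii) and \eqref{inner}, $U^{(1)}(O)\leq800$. The function $U^{(2)}$ has the Lipschitz constant
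\[
\epsilon=\int_{a^2>3S/4}a\,d\mu.
\]
For these discs $a^3/\ell\geq\frac34aR$. Hence \eqref{inner} and \eqref{outer} give
\begin{equation}\label{eps}
\epsilon\leq14\,\delta^{1/4}+\frac{400}{3\delta^2R}\qquad\mbox{for every }0<\delta\leq\tfrac14.
\end{equation}
We have shown that $U(O)-U(x)\leq800+\epsilon r$. Consequently
\begin{equation}\label{lower}
-799-\epsilon r-\frac{r^2}{R^2}\leq u\leq1\qquad\mbox{on }B(R).
\end{equation}
By the convexity of $U(\cdot,0)$ we also have
\begin{equation}\label{betasmall}
\frac\beta4\leq-U_s(S,0)\leq\frac{U(O)-U(S,0)}S\leq\frac{800+\epsilon R}{R^2}.
\end{equation}

\emph{Step 4: passage to the limit.} Suppose that there are fixed points with $R_j\to\infty$, where $L$ and $q$ may depend on $j$. By \eqref{eps}, $\epsilon_j\to0$. By \eqref{betasmall}, $\beta_j\to0$. Also $\kappa_j\leq R_j^{-2}\to0$. The functions $u_j$ satisfy
\[
-\triangle u_j=\f(u_j)-\beta_j+6\kappa_j\qquad\mbox{in }B(R_j),
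\]
and they are locally uniformly bounded by \eqref{lower}. By interior elliptic estimates, a subsequence converges in $C^1_{\rm loc}$ to a solution $u_\infty$ of $-\triangle u_\infty=\f(u_\infty)$ in $\RR^3$. This solution is $C^2$, since $\f$ is H\"older continuous. It is symmetric and nonincreasing in $|z|$, and
\[
-799\leq u_\infty\leq1=u_\infty(O).
\]
Lemma \ref{L4} gives $u_\infty=\theta$. On the other hand, $u_j(s,0)>0$ for $s<R_j^2$, so $u_\infty\geq0$ on the whole plane $z=0$. This contradicts {\bf (F)}. $\square$

\section{Shape of the surface}

For slowly rotating polytropes, oblateness was shown in \cite[Section 5]{JM} by an expansion in $\beta$. The following description holds on all of $\mathfrak C$.

\begin{Theorem}\label{T2}
Let $(w,\beta)\in\mathfrak C$.

{\rm(i)} We have $\mathfrak R=\{\varpi<R,\ |z|<Z(\varpi)\}$, where $Z$ is continuous and strictly decreasing on $[0,R]$, and $Z(R)=0$. Moreover $\partial u/\partial r<0$ on $\overline{\mathfrak R}\setminus\{O\}$, except on the equator when $q=1$. With that exception, the surface is $C^2$ and satisfies the physical vacuum condition $\nabla u\neq0$.

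{\rm(ii)} The flattening and the angular velocity satisfy
\[
\frac R{Z(0)}\geq1+\frac q2,\qquad\Omega^2\geq q\,\frac{\mathsf GM}{(\mathsf aR)^3},
\]
where $M$ is the total mass.

{\rm(iii)} If $q=1$, then $\nabla u=0$ on the equator, and the limit
\[
\tau=\lim_{\varpi\to R-0}\frac{Z(\varpi)}{R-\varpi}
\]
exists and satisfies $1<\tau<\sqrt3$. So the equator is an edge, whose interior angle $2\arctan\tau$ lies strictly between $90^\circ$ and $120^\circ$.
\end{Theorem}

Proof. (i) We know that $u(s,0)>0$ for $s<S$, that $u_z<0$ for $z>0$, and that $u\leq0$ on $r=R$. So for $\varpi<R$ there is a unique positive zero $Z(\varpi)\leq\sqrt{R^2-\varpi^2}$. It is a $C^2$ function by the implicit function theorem.

Let $(s,z)\in\overline{\mathfrak R}$ with $z\neq0$. Then $u(S,z)<0\leq u(s,z)$, and convexity gives
\begin{equation}\label{us}
u_s<0\qquad\mbox{on }\overline{\mathfrak R}\cap\{z\neq0\}.
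\end{equation}
On the plane $z=0$ we have $u_s(s,0)<u_s(S,0)=(1-q)U_s(S,0)\leq0$ for $s<S$. The assertions follow, because $r\,\partial u/\partial r=2su_s+zu_z$.

(ii) The mean of $U$ over the sphere of radius $r$ is at most $M_1/(4\pi r)$, with equality for $r=R$. Since $U$ is oblate,
\begin{equation}\label{means}
U(0,Z(0))\leq\frac{M_1}{4\pi Z(0)},\qquad U(S,0)\geq\frac{M_1}{4\pi R}.
\end{equation}
Next let $x=(R,0,0)$, $|x'|=r'<R$ and $d=|x-x'|$. Then
\[
-x\cdot\nabla_x\frac1d=\frac12\Big(\frac{R^2-r'^2}{d^3}+\frac1d\Big),\qquad d^2=R^2+r'^2-2R\varpi'\cos\phi'.
\]
For fixed $r'$, this kernel is a convex function of $\varpi'\cos\phi'$. Its average in $\phi'$ is therefore nondecreasing in $\varpi'$. The density $\varrho$ is also nondecreasing in $\varpi'$ on the sphere $|x'|=r'$, and the mean of the kernel over this sphere is $1/R$. Chebyshev's inequality for similarly ordered functions gives
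\begin{equation}\label{force}
-2SU_s(S,0)\geq\frac{M_1}{4\pi R}.
\end{equation}
By \eqref{defq}, this gives $\beta\geq qM_1/(2\pi R^3)$, which is the bound on $\Omega^2$. Finally, $u$ vanishes at both the pole and the equator, so
\[
U(0,Z(0))=U(S,0)-qSU_s(S,0).
\]
Together with \eqref{means} and \eqref{force}, this gives the bound on $R/Z(0)$.

(iii) We use the coordinates $(\varpi,z)$, and evaluate at the equator. There $u=u_\varpi=u_z=u_{\varpi z}=0$ and $\varrho=0$. The equation $\triangle u=\beta-\varrho$ gives $u_{\varpi\varpi}=\beta+k$, where $k=-U_{zz}$.

The density is not spherically symmetric. Otherwise both $U$ and $u$ would be so near $O$, which is impossible for $\beta>0$. By Lemma \ref{L1}, $XU$ is a positive superharmonic function in the quadrant. Hopf's lemma at $(R,0,0)$ gives
\[
0<\partial_3XU=U_\varpi+Rk=R\Big(k-\frac\beta2\Big).
\]
On the surface, Taylor's formula reads
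\[
0=(\beta+k)(R-\varpi)^2-kZ^2+o\big((R-\varpi)^2+Z^2\big).
\]
Hence $\tau^2=1+\beta/k$, and this number lies in $]1,3[$. $\square$

\begin{Remark}
The values $R/Z(0)=1+q/2$ and $120^\circ$ are those of the Roche model, in which all the mass lies at the center. The edge in {\rm(iii)} is of the wedge type in the classification of \cite{CW}.
\end{Remark}

\section{Absence of bar-shaped neutral modes}

In this section we suppose that
\begin{equation}\label{Bplus}
\rho P''\leq P'\qquad\mbox{for }0<\rho\leq\rO.
\end{equation}
This means that $\f$ is convex. It holds for polytropes with $\gamma\leq2$ and for white dwarfs. Put $V=\f'(w)$ on $\mathfrak R$ and $V=0$ elsewhere. Then $V$ is bounded, positive on $\mathfrak R$, and nonincreasing in $\varpi$. The density is Lipschitz continuous, and $\nabla\varrho=V\nabla u$ almost everywhere.

For a perturbation $h$ with azimuthal number $m\geq1$, the linearized equilibrium equation is $h=\K(Vh)$. A nonzero solution with $m=2$ is the neutral mode associated with a bifurcation of Jacobi type.

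\begin{Theorem}\label{T3}
Assume \eqref{Bplus}, and let $(w,\beta)\in\mathfrak C$. Let $m\geq2$ be an integer. If $h=\tilde h(\varpi,z)\sin m\phi$ is continuous and $h=\K(Vh)$, then $h=0$.
\end{Theorem}

Proof. Let $Q=\{x_1>0,\ x_2>0\}$ and $Q_m=\{0<\phi<\pi/m\}\subset Q$. Define $F=V|h|$ on $Q_m$ and $F=0$ on $Q\setminus Q_m$. Extend $F$ to be odd in $x_1$ and in $x_2$, and put $H=\K F\in C^1$.

Suppose that $h\neq0$. Then $F\neq0$, and $H>0$ in $Q$ by the maximum principle. The functions $H\pm h$ are superharmonic in $Q_m$, nonnegative on its boundary, and tend to zero at infinity. Hence $|h|\leq H$ in $Q_m$, and so $F\leq VH$ in $Q$.

By Proposition \ref{P1},
\[
\Psi=\partial_1\partial_2u=\partial_1\partial_2U=4x_1x_2U_{ss}\geq0\qquad\mbox{in }Q.
\]
Since $\Psi=\partial_2\K(V\partial_1u)$, Fubini's theorem and parity give
\[
\int_QF\Psi=-\int_QV\,\partial_1u\,\partial_2H=\int_QVH\Psi-\int_QV\,\partial_2(H\partial_1u).
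\]
Therefore
\begin{equation}\label{sign}
\int_QV\,\partial_2(H\partial_1u)\geq0.
\end{equation}

Now fix $x_1>0$ and $x_3\neq0$ such that the half-line $x_2>0$ meets $\mathfrak R$. On this half-line each nonempty set $\{V>c\}$, $c>0$, is an interval. It starts at $x_2=0$, where $H=0$, and ends at a point $p_c\in\overline{\mathfrak R}\cap Q$. By \eqref{us},
\[
\int_0^\infty V\,\partial_2(H\partial_1u)\,dx_2=\int_0^{\sup V}(H\partial_1u)(p_c)\,dc<0,
\]
where the supremum is taken on the half-line. This contradicts \eqref{sign}. $\square$\\

Theorem \ref{T3} proves, for $\nu\geq1$, what James \cite{James} observed numerically for $\nu>0.808$.

\section{Necessity of $\gamma>6/5$}

\begin{Theorem}\label{T4}
If $P=\mathsf A\rho^\gamma$ with $1<\gamma\leq6/5$, then there is no monotone star, whatever the angular velocity.
\end{Theorem}

We first show that convexity in $s$ is automatic when $\f$ is convex. The proof uses moving planes in integral form, as in \cite{CLO}.

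\begin{Lemma}\label{L6}
Assume {\bf (A)} and \eqref{Bplus}. For every monotone star, $w$ is convex in $s$.
\end{Lemma}

Proof. As $w$ is Lipschitz continuous, so is $\varrho$, and $u\in C^2$. Define $V$ as in Section 6. The function $g=-\varpi^{-1}\partial_\varpi u$ is bounded and continuous, and $g\geq0$ on $\mathfrak R$. We have $-\partial_1U=\K(x_1Vg)$.

Regard functions of $(\varpi,z)$ as functions of $y=(y',z)\in\RR^4\times\RR$, with $\varpi=|y'|$. Let $\K_5=(-\triangle)^{-1}$ be the Newtonian potential in $\RR^5$. For axisymmetric $G$ we have $\triangle_{\RR^3}(x_1G)=x_1\triangle_{\RR^5}G$. It follows that $\K(x_1G)=x_1\K_5G$, first for smooth compactly supported $G$, and then for bounded compactly supported $G$ by approximation. Hence
\[
g+\frac\beta2=\K_5(Vg).
\]

For $\lambda>0$ let $\Sigma_\lambda=\{y_1>\lambda\}$, let $y^\lambda$ be the reflection of $y$ in $\partial\Sigma_\lambda$, and put $d_\lambda(y)=g(y)-g(y^\lambda)$. In $\Sigma_\lambda$, the function $d_\lambda$ is the Green potential of
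\[
b_\lambda(y)=(Vg)(y)-(Vg)(y^\lambda).
\]
We have $V(y)\leq V(y^\lambda)$ in $\Sigma_\lambda$, and $g\geq0$ wherever $V>0$. So $b_\lambda\leq Vd_\lambda$. The Green function is positive and is bounded by the Newtonian kernel. Therefore
\begin{equation}\label{mp}
\sup_{\Sigma_\lambda}(d_\lambda\vee0)\leq C\,\big|\{d_\lambda>0\}\cap\mathfrak R\cap\Sigma_\lambda\big|^{2/5}\sup_{\Sigma_\lambda}(d_\lambda\vee0).
\end{equation}

For $\lambda\geq R$ this gives $d_\lambda\leq0$ in $\Sigma_\lambda$. Suppose that $d_\lambda\leq0$ in $\Sigma_\lambda$ for some $\lambda>0$. Then $b_\lambda\leq0$. Moreover $b_\lambda\not\equiv0$, since the nonzero compactly supported function $Vg$ cannot be symmetric about two parallel hyperplanes. Thus $d_\lambda<0$ in $\Sigma_\lambda$. For all nearby values of $\lambda$ the measure in \eqref{mp} is then small, so that $d_\lambda\leq0$ for these values as well. The set of $\lambda>0$ with $d_\lambda\leq0$ in $\Sigma_\lambda$ is thus nonempty, open and closed. So it is all of $]0,\infty[$.

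Consequently $g=-2u_s$ is nonincreasing in $\varpi$, and $u$ is convex in $s$. For fixed $z$, the function $w$ equals $u$ up to the first zero of $w$ and vanishes afterwards. Hence $w$ is convex in $s$. $\square$\\

Proof of Theorem \ref{T4}. Let $(w,\beta)$ be a monotone star with $\nu\geq5$. Write
\[
u=U+\frac\beta4s-\Lambda,\qquad\mbox{where}\qquad\Lambda=U(S,0)+\frac\beta4S>\frac\beta4S.
\]
Put
\[
\Pi=\frac1{\nu+1}\int w^{\nu+1},\qquad I=\frac\beta4\int\varrho s,\qquad N=\frac12\int\varrho U.
\]
We compute $\int\varrho u$ and $\int\varrho\,x\cdot\nabla u$, using $\int\varrho\,x\cdot\nabla U=-N$. This gives
\[
(\nu+1)\Pi=2N+I-\Lambda M_1,\qquad-3\Pi=-N+2I.
\]
Eliminating $N$, we obtain
\begin{equation}\label{poh}
(\nu-5)\Pi=5I-\Lambda M_1.
\end{equation}
By Lemma \ref{L6}, $w(s,z)/(S-s)$ is nonincreasing in $s\in[0,S[$. Chebyshev's inequality with the weight $(S-s)^\nu$ gives
\[
\int_0^Ss\,w^\nu ds\leq\frac S{\nu+2}\int_0^Sw^\nu ds
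\]
for each $z$. Hence $5I\leq\frac57\cdot\frac\beta4SM_1<\Lambda M_1$. The right-hand side of \eqref{poh} is thus negative, while the left-hand side is nonnegative. This is a contradiction. $\square$

\section{Supplementary remark}

For polytropes, the range of $q$ in Theorem \ref{T1} is optimal, and so is the lower bound on $\gamma$ within the class of monotone stars. Two questions remain open.

First, we do not know whether Theorem \ref{T1} holds for $\gamma>3$. The present method stops at $\gamma=3$. A superposition \eqref{discs} vanishes at its edge at least as fast as the square root of the distance, and this is incompatible with a physical vacuum when $\nu<1/2$.

Second, we have not proved that $\mathfrak C$ is a curve, or that $q$ determines the star. The missing information is nondegeneracy with respect to axisymmetric perturbations, such as the Heilig-Lichtenstein condition of \cite{JM}, for stars far from the sphere.

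We also note that our theorems concern constant angular velocity. They do not contain the results of \cite{JM,SW19,SW20} on differential rotation. When $\Omega$ decreases outwards, the centrifugal potential is concave in $s$, and Proposition \ref{P2} is no longer available.

\vspace{8mm}

{\bf\large Appendix}\\

Proof of Lemma \ref{L2}. Fix $h$ and put $\psi(s)=\varrho(s,h)$. If $\psi\equiv0$, we take $a=0$. Otherwise $\psi>0$ exactly on an interval $[0,s_0[$, and $s_0+h^2\leq R^2$. The function $\psi^2=\f^2\circ w(\cdot,h)$ is convex, because $\f^2$ is convex and nondecreasing. So $\psi^2$ is strictly decreasing on $[0,s_0]$. Its inverse $\varsigma$ is continuous, convex and decreasing.

Define
\[
m(\sigma)=\frac2\pi\int_0^{\psi(\sigma)}\frac{dy}{\sqrt{\varsigma(y^2)-\sigma}}\qquad\mbox{for }0<\sigma<s_0,
\]
and $m(\sigma)=0$ for $\sigma\geq s_0$. For $0\leq s<s_0$, Tonelli's theorem gives
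\[
\int_s^\infty\frac{m(\sigma)\,d\sigma}{2\sqrt{\sigma-s}}
=\frac1\pi\int_0^{\psi(s)}\int_s^{\varsigma(y^2)}\frac{d\sigma}{\sqrt{(\varsigma(y^2)-\sigma)(\sigma-s)}}\,dy=\psi(s).
\]
For $s\geq s_0$ both ends of this identity vanish.

We claim that $m$ is nonincreasing. Put $p=\psi(\sigma)^2$ and substitute $y=\tau\sqrt p$. Since
\[
\varsigma(\tau^2p)-\varsigma(p)=p\int_{\tau^2}^1|\varsigma'(tp)|\,dt,
\]
we find
\[
m(\sigma)=\frac2\pi\int_0^1\Big(\int_{\tau^2}^1|\varsigma'(tp)|\,dt\Big)^{-1/2}d\tau.
\]
By convexity, $|\varsigma'|$ is nonincreasing. So the right-hand side is nondecreasing in $p$, and hence nonincreasing in $\sigma$.

For $\xi>0$, the set $\{\sigma>0\,|\,m(\sigma)>\xi\}$ is therefore empty or an interval starting at $0$. Call its length $a(\xi,h)^2$. Then $a^2\leq s_0$, and
\[
\psi(s)=\int_0^\infty\int_{s<\sigma<a(\xi,h)^2}\frac{d\sigma}{2\sqrt{\sigma-s}}\,d\xi=\int_0^\infty\sqrt{(a(\xi,h)^2-s)\vee0}\;d\xi.
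\]
Finally, $\varsigma(y^2)$ is the length of $\{s\,|\,\varrho(s,h)>y\}$. So $\varsigma$, $m$ and $a$ are Borel functions of their arguments and $h$ jointly. $\square$

\begin{thebibliography}{99}

\bibitem{AC} L. Ambrosio and X. Cabr\'e, Entire solutions of semilinear elliptic equations in $\RR^3$ and a conjecture of De Giorgi, J. Amer. Math. Soc. 13 (2000), 725--739.

\bibitem{AB} J. F. G. Auchmuty and R. Beals, Variational solutions of some nonlinear free boundary problems, Arch. Rational Mech. Anal. 43 (1971), 255--271.

\bibitem{BCN} H. Berestycki, L. Caffarelli and L. Nirenberg, Further qualitative properties for elliptic equations in unbounded domains, Ann. Scuola Norm. Sup. Pisa 25 (1997), 69--94.

\bibitem{BT} J. Binney and S. Tremaine, Galactic Dynamics, 2nd ed., Princeton Univ. Press, 2008, Chapter 2.

\bibitem{Browder} F. E. Browder, On continuity of fixed points under deformations of continuous mappings, Summa Brasil. Math. 4 (1960), 183--191.

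\bibitem{Chandra} S. Chandrasekhar, An Introduction to the Study of Stellar Structure, Univ. of Chicago Press, 1939.

\bibitem{EFE} S. Chandrasekhar, Ellipsoidal Figures of Equilibrium, Yale Univ. Press, 1969.

\bibitem{CW} S. Chanillo and G. S. Weiss, A remark on the geometry of uniformly rotating stars, J. Differential Equations 253 (2012); arXiv:1109.3046.

\bibitem{CLO} W. Chen, C. Li and B. Ou, Classification of solutions for an integral equation, Comm. Pure Appl. Math. 59 (2006), 330--343.

\bibitem{CLW} M. Cheng, Z. Lin and Y. Wang, Secular instability and the turning-point principle for rigidly rotating viscous stars, arXiv:2609.10098.

\bibitem{Hachisu} I. Hachisu, A versatile method for obtaining structures of rapidly rotating stars, Astrophys. J. Suppl. 61 (1986), 479--507.

\bibitem{Heilig} U. Heilig, On Lichtenstein's analysis of rotating Newtonian stars, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 60 (1994), 457--487.

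\bibitem{James} R. A. James, The structure and stability of rotating gas masses, Astrophys. J. 140 (1964), 552--582.

\bibitem{JM} J. Jang and T. Makino, On rotating axisymmetric solutions of the Euler-Poisson equations, J. Differential Equations 266 (2019); arXiv:1712.05241.

\bibitem{Jeans} J. H. Jeans, Problems of Cosmogony and Stellar Dynamics, Cambridge Univ. Press, 1919.

\bibitem{Li} Y. Y. Li, On uniformly rotating stars, Arch. Rational Mech. Anal. 115 (1991), 367--393.

\bibitem{Lich} L. Lichtenstein, Untersuchungen \"uber die Gleichgewichtsfiguren rotierender Fl\"ussigkeiten, deren Teilchen einander nach dem Newtonschen Gesetze anziehen, Math. Z. 36 (1933), 481--562.

\bibitem{Makino} T. Makino, On the existence of positive solutions at infinity for ordinary differential equations of Emden type, Funkcial. Ekvac. 27 (1984), 319--329.

\bibitem{SW17} W. A. Strauss and Y. Wu, Steady states of rotating stars and galaxies, SIAM J. Math. Anal. 49 (2017); arXiv:1703.04067.

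\bibitem{SW19} W. A. Strauss and Y. Wu, Rapidly rotating stars, Comm. Math. Phys. 368 (2019); arXiv:1804.05413.

\bibitem{SW20} W. A. Strauss and Y. Wu, Rapidly rotating white dwarfs, Nonlinearity 33 (2020), 4783--4798.

\bibitem{Wang} Y. Wang, Slow uniform rotation reduces the critical adiabatic exponent for the stability of gaseous stars, arXiv:2608.20764.

\bibitem{Whyburn} G. T. Whyburn, Topological Analysis, Princeton Univ. Press, 1958.

\bibitem{Wu} Y. Wu, Global continuation and the theory of rotating stars, Quart. Appl. Math. 78 (2020); arXiv:2306.11178.

\end{thebibliography}

\end{document}
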